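# Rigidity and mild mixing of linear flows on torus covers and Veech surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ferenczi and Hubert proved that an irrational linear flow on a square-tiled surface of genus at least two is rigid if and only if its slope has unbounded partial quotients. We extend this to a necessary and sufficient condition for every finite branched cover of the torus. For square-tiled surfaces in the non-rigid case, we find the largest rigid factor. We then treat all remaining Veech surfaces: on a non-arithmetic Veech surface, the flow in almost every direction is mildly mixing, that is, it has no nontrivial rigid factor. This answers a question of Ferenczi and Hubert and strengthens the weak mixing theorem of Avila and Delecroix.

## 1. Introduction

Let $X$ be a compact translation surface, $\Sigma$ its set of cone points, $m$ its normalized area, and $\|\cdot\|$ the norm of $L^2(m)$. For $w\in\mathbb R^2$, let $T_w$ move each point along the straight segment with holonomy $w$. This map is defined almost everywhere and preserves $m$. For a unit vector $\theta$, the linear flow is $\varphi_t=T_{t\theta}$.

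The flow is *rigid* if there are $t_n\to\infty$ with $f\circ\varphi_{t_n}\to f$ for all $f\in L^2$. It is *mildly mixing* if no nonconstant $f$ has this property along any sequence $t_n\to\infty$. We say that it has a *gap* on a subspace $\mathcal H\subset L^2$ if there is $\varepsilon_0>0$ with
$$\liminf_{t\to\infty}\|f\circ\varphi_t-f\|\ge\varepsilon_0\|f\|\qquad\text{for all }f\in\mathcal H .$$
The left side is a 2-Lipschitz function of $f$, so it suffices to prove such a bound on a dense set.

### Known results

1. On a square-tiled surface of genus at least two, a flow of irrational slope is rigid if and only if the slope has unbounded partial quotients (Ferenczi–Hubert [FH1]).

2. In [FH2] the same authors study extensions $(x,i)\mapsto(x+\alpha,\sigma(x)i)$ of rotations by permutation-valued step functions. These correspond to torus covers with several branch points. They prove rigidity when $\alpha$ has unbounded partial quotients, and non-rigidity under linear recurrence. In the remaining "grey zone" they obtain partial results and leave the general characterization open.

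3. A Veech surface is *non-arithmetic* if it is not a linear image of a square-tiled surface. On such a surface almost every direction is weakly mixing (Avila–Delecroix [AD]; see [ACF] for general translation surfaces). On the other hand, the rigid directions contain a dense $G_\delta$ of positive Hausdorff dimension [FH1]. Ferenczi and Hubert ask whether a typical direction on a primitive Veech surface is rigid [FH1, Question 4].

Mildly mixing examples were constructed by Frączek [Fr] and Robertson [Ro]. A recent non-rigidity criterion for substitutions is in [HS]. None of these concerns almost every direction on a fixed surface.

### New results

Let $X\to\mathbb T=\mathbb R^2/\mathbb Z^2$ be a finite cover, possibly disconnected, branched over an arbitrary finite set $B$. A *$(t,\varepsilon)$-box* is an embedded closed rectangle in $\mathbb T$ with one side parallel to $\theta$ of length at most $\varepsilon t$, and the other side of length at most $\varepsilon/t$.

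We say that *the branching cancels* in direction $\theta$ if the following holds for every $\varepsilon>0$. For some arbitrarily large $t$, the set $B$ is covered by the interiors of pairwise disjoint $(t,\varepsilon)$-boxes, and the monodromy around the boundary of each box is trivial.

**Theorem A.** *If $\theta$ has irrational slope, the flow on $(X,m)$ is rigid if and only if the slope has unbounded partial quotients or the branching cancels.*

A single true branch point cannot cancel, so this contains the theorem of [FH1]. Each skew product of [FH2] is the return map, with constant return time, of a flow on a torus cover. Such a map is rigid exactly when the flow is, because rigidity times of the flow must approach multiples of the return time. Theorem A therefore settles the grey zone for Lebesgue measure.

**Theorem B.** *Let $X$ be a connected square-tiled surface, and let $\theta$ have irrational slope with bounded partial quotients. There is an intermediate cover $X\to Y\to\mathbb T$, with $Y$ a torus, such that the flow has a gap on $L^2(X)\ominus L^2(Y)$. In particular, $Y$ is the largest rigid factor.*

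The main result concerns all other Veech surfaces.

**Theorem C.** *Let $X$ be a non-arithmetic Veech surface. For Lebesgue almost every $\theta$, the flow has a gap on the space of mean-zero functions, with $\varepsilon_0$ depending only on $X$. In particular it is mildly mixing, and not rigid.*

So the answer to the question of [FH1] is negative: a Veech surface is rigid in almost every direction if it is arithmetic, and mildly mixing in almost every direction otherwise. For example, the billiard in a regular $n$-gon, $n\ne3,4,6$, is mildly mixing on almost every invariant surface. By item 3, "almost every" cannot be replaced by "every minimal".

The proof also gives Theorem C for the stationary measure of any admissible random walk on the Veech group (Section 3), with $\varepsilon_0$ depending on the walk.

**Method.** Theorems A and B follow by examining the commutator of $\varphi_t$ with a small transverse translation. For Theorem C, call $t$ an almost period of $f$ if $f\circ\varphi_t$ is close to $f$. We show that one large almost period forces Veech's lattice condition for eigenvalues [V1] to hold approximately at *most smaller scales*. We show separately that this is impossible.

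The two probabilistic estimates use drift functions in the manner of Eskin–Margulis [EM] and Athreya [At]. The summation over sequences of lattice points is modelled on [AF] and [BS]. Extracting a small almost period from a large one is in the spirit of Ratner's shearing argument [Ra]; compare also [HS].

## 2. Torus covers

Let $\omega$ be a unit vector perpendicular to $\theta$, and write $v\in\mathbb Z^2\setminus\{0\}$ as $v=q\theta+h\omega$. Since the slope is irrational, $h\to0$ forces $|q|\to\infty$. The partial quotients are bounded if and only if $|qh|$ is bounded below as $h\to0$. *Rescaling at time $t$* means applying the area-preserving map $\theta\mapsto\theta/t$, $\omega\mapsto t\omega$.

The commutator
$$\mathcal K_{t,h}=T_{h\omega}\circ\varphi_t\circ T_{-h\omega}\circ\varphi_{-t}$$
preserves the fibres of $X\to\mathbb T$. It acts on each fibre by the monodromy around a $t\times h$ rectangle. By the triangle inequality,
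$$\|f\circ\mathcal K_{t,h}-f\|\le2\|f\circ\varphi_t-f\|+2\|f\circ T_{h\omega}-f\|.\tag{1}$$

### Proof of Theorem A

*Sufficiency.* Let $d$ be the degree of the cover. For $v=q\theta+h\omega\in\mathbb Z^2$, the map $T_v$ permutes each fibre, so $T_{d!v}=\mathrm{id}$. Let $\Delta$ be the triangle with vertices $0,\ d!v,\ d!q\theta$. Then
$$\varphi_{d!q}(x)=T_{-d!h\omega}(x)\tag{2}$$
whenever the loop $\partial\Delta$, based at the projection of $x$, has trivial monodromy. It suffices to find nonzero vectors $v$ with $h\to0$ for which (2) holds on sets of measure tending to one.

If the partial quotients are unbounded, choose $v$ with $h\to0$ and $qh\to0$. The area of $\Delta$ tends to zero, and so does the measure of the set of translates of $\Delta$ meeting $B$.

If the branching cancels, take a family of at most $|B|$ boxes as in the definition and rescale at time $t$. By Minkowski's theorem some $v\ne0$ has rescaled length at most 2, so $|h|\le2/t$. The rescaled boxes have diameter at most $2\varepsilon$. Outside a set of base points of measure $O(\varepsilon)$, the loop $\partial\Delta$ therefore avoids all of them. The restriction of the cover to the complement of the boxes extends to an unbranched cover of $\mathbb T$, and the loop is contractible in $\mathbb T$. Hence its monodromy is trivial. Now let $\varepsilon\to0$ and $t\to\infty$.

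*Necessity.* Suppose that the partial quotients are bounded and that $(t_n)$ is a rigidity sequence. Pull the cover back to the plane and rescale at time $t_n$. Along a subsequence, the rescaled lattices converge to a lattice $L$. This lattice has no nonzero vector parallel to $\theta$, by the lower bound on $|qh|$. We may also assume that the lifts of $B$ converge to a finite union $B_\infty$ of cosets of $L$.

After passing to a further subsequence, the monodromy around a small circle about each $b\in B_\infty$ is either eventually trivial or eventually nontrivial. In the second case call $b$ *essential*. If no point is essential, small squares about the points of $B_\infty/L$ show that the branching cancels.

Suppose that some point is essential. The line through it parallel to $\theta$ contains only finitely many points of $B_\infty$. Let $b$ be the first essential one. For some small $h>0$ there is a $1\times h$ rectangle which contains $b$ and no other essential point, and whose boundary avoids $B_\infty$. For large $n$, all translates of this rectangle by vectors in a fixed small disc have nontrivial monodromy.

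Thus $\mathcal K_{t_n,h/t_n}$ moves every point of a set of measure bounded below to a different point of its fibre. Outside any fixed neighbourhood of the ramification points, distinct points of a fibre are a definite distance apart. So these commutators do not converge to the identity in measure. This contradicts (1). ∎

### Proof of Theorem B

Let $\widetilde X\to\mathbb T$ be the Galois closure, with deck group $G$, and write $X=\widetilde X/H$. The surface $\widetilde X$ is square-tiled, so its flow is minimal and uniquely ergodic [V2]. The stabilizer of a point $p$ above $0$ is generated by the element $g_p$ that turns through angle $2\pi$ about $p$. The $g_p$ generate a normal subgroup $N$. The cover $Y=\widetilde X/HN$ is unbranched, so it is a torus.

Choose $c>0$ so that, for large $t$ and $h=c/t$, the rectangle $\{s\theta+s'\omega:|s|\le t,\ |s'|\le h\}$ contains no nonzero lattice point. Its quadrant $0<s<t$, $0<s'<h$ lifts to an embedded rectangle $P\subset\widetilde X$ with a corner at $p$ and measure $c/|G|$. For $x\in P$, the path defining $\mathcal K_{t,h}x$ winds once around $p$ and encloses no other branch point. Hence $\mathcal K_{t,h}=g_p^{\pm1}$ on $P$, with a fixed sign.

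The set $P$ is a union of orbit segments of length $t$. For continuous $f$ on $\widetilde X$, unique ergodicity gives
$$\int_P|f\circ\mathcal K_{t,h}-f|^2\,dm\longrightarrow\frac c{|G|}\,\|f\circ g_p-f\|^2 .$$
Every element of $N$ is a product of at most $|G|$ of the $g_p$. Writing $f_N$ for the average of $f$ over $N$, we obtain from (1)
$$\liminf_{t\to\infty}\|f\circ\varphi_t-f\|\ge\frac{\sqrt c}{2|G|^{3/2}}\,\|f-f_N\|.$$
This extends to all $f\in L^2(\widetilde X)$. If $f\in L^2(X)\ominus L^2(Y)$, then $f_N=0$. ∎

## 3. Veech surfaces and random walks

From now on $X$ is a non-arithmetic Veech surface of area one, and $\Gamma\subset\mathrm{SL}_2(\mathbb R)$ is its Veech group. Let $\Lambda\subset\mathbb R^2$ be the $\Gamma$-invariant group of holonomies of closed curves. The letters $c,C$ denote positive constants which may change from line to line. We use two standard facts.

**(F1)** [V2] The holonomy vectors of saddle connections form finitely many $\Gamma$-orbits. In a saddle connection direction, $X$ decomposes into cylinders, and some product of powers of their Dehn twists is affine with nontrivial unipotent derivative. In every other direction the flow is minimal and uniquely ergodic.

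**(F2)** The trace field $K$ is totally real [HL] and has degree $r\ge2$ [GJ]. In a suitable basis of $\mathbb R^2$, the rational span of $\Lambda$ is $K^2$ [KS], so $\Gamma\subset\mathrm{SL}_2(K)$.

Fix a norm $|\cdot|_\Lambda$ on the $2r$-dimensional space $\Lambda\otimes\mathbb R$. Put
$$V=\operatorname{Hom}(\Lambda,\mathbb R),\qquad Z=\operatorname{Hom}(\Lambda,\mathbb Z),$$
with the right action $zg=z\circ g$ of $\Gamma$. By (F2), $V=\bigoplus_\sigma V_\sigma$, where $\sigma$ runs over the embeddings of $K$ and $V_\sigma$ consists of the linear forms in $\sigma(\lambda)$, $\lambda\in\Lambda$. In particular $V_{\rm id}=(\mathbb R^2)^*$.

Let $u$ be the equivariant projection onto $\bigoplus_{\sigma\ne\rm id}V_\sigma$. Choose a Euclidean norm on $V$ for which the summands are orthogonal and nonzero elements of $Z$ have norm at least 1. Write $\langle z\rangle=1+|z|$.

The components of an element of $\Lambda$ or $Z$ are the Galois conjugates of a vector in $K^2$ with bounded denominators. Taking the field norm of a nonzero coordinate gives $|\lambda|\,|\lambda|_\Lambda^{r-1}\ge c$ and $|z|\,|u(z)|^{r-1}\ge c$. Since $r\ge2$, it follows that
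$$|\lambda|\ge c|\lambda|_\Lambda^{1-r}\quad(0\ne\lambda\in\Lambda),\qquad|u(z)|\ge c/|z|\quad(0\ne z\in Z).\tag{3}$$
The holonomy of a closed curve of length $L$ has $|\cdot|_\Lambda$-norm at most $CL$. Hence $g^{\pm1}$ act on $V$ with norm at most $C\|g\|$.

### The random walk

Call a probability measure $\mu$ on $\Gamma$ *admissible* if its support generates a Zariski dense subgroup and $\sum\mu(g)\|g\|^s<\infty$ for some $s>0$. It then has a unique stationary measure $\nu$ on the projective line, and $\nu$ has no atoms [BL].

**(F3)** There is an admissible $\mu$ for which $\nu$ is Lebesgue measure.

One takes the discretization of Brownian motion, due to Furstenberg [Fu] and Lyons–Sullivan [LS], on a torsion-free subgroup of finite index. The moment condition for non-uniform lattices is proved by Deroin and Dujardin [DD, §2].

Fix any admissible $\mu$. We shall prove Theorem C for $\nu$-almost every direction. Let $(g_n)_{n\in\mathbb Z}$ be independent with law $\mu$, and let $\gamma_n=g_1\cdots g_n$.

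Each Galois conjugate of the group generated by the support is Zariski dense in $\mathrm{SL}_2(\mathbb R)$, hence unbounded and strongly irreducible. By Furstenberg's theory, each conjugate walk has a positive Lyapunov exponent, and the expected growth rate of a unit vector converges to it uniformly [BL, Part A, Ch. II–III]. A Taylor expansion in $s$, as in [EM, Lemma 4.2], then shows that for all small $s>0$,
$$\mathbb E|\gamma_nw|^{-s}\to0,\qquad\mathbb E|v\gamma_n|^{-s}\to0,$$
uniformly over unit vectors $w\in\mathbb R^2$ and $v\in V$. For $v$, use its largest component.

Fix a small $a\in(0,1/6)$ with $\mathbb E\|g\|^{2a}<\infty$, and replace $\mu$ by a convolution power. This does not change $\nu$. Using Cauchy–Schwarz for the second line, we may assume
$$\mathbb E|gw|^{-a}\le\tfrac14|w|^{-a}\qquad(0\ne w\in\mathbb R^2),\tag{4}$$
$$\mathbb E\big[\langle dg\rangle^{-3a}|vg|^{-a}\big]\le\tfrac12\langle d\rangle^{-3a}|v|^{-a}\qquad(d\in Z,\ 0\ne v\in V).\tag{5}$$

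Let $\theta$ and $\omega$ now be unit vectors spanning the stable and unstable Oseledets lines of the cocycle $\gamma_n^{-1}$. The first line has law $\nu$. The second has the stationary law of the inverse walk. Almost surely they are distinct and neither is a saddle connection direction. Define unit vectors $\theta_n,\omega_n$ and positive numbers $\rho_n,\rho'_n$ by
$$\gamma_n\theta_n=\rho_n\theta,\qquad\gamma_n\omega_n=\rho_n'\omega .$$
Then, for some $\chi>0$,
$$\rho_n=e^{\chi n+o(n)},\qquad\rho_n'=e^{-\chi n+o(n)}.\tag{6}$$
The sequence $(\mathbb R\theta_n,\mathbb R\omega_n,\rho_{n+1}/\rho_n,\rho'_{n+1}/\rho'_n)$ is stationary and ergodic.

For each $g\in\Gamma$ choose an affine automorphism $\psi_g$ with derivative $g$. Put
$$\Psi_n=\psi_{g_1}\circ\cdots\circ\psi_{g_n},\qquad\operatorname{dist}_n(x,x')=\operatorname{dist}(\Psi_n^{-1}x,\Psi_n^{-1}x').$$
The map $\Psi_n$ preserves $m$, and $\Psi_n\circ T_w=T_{\gamma_nw}\circ\Psi_n$.

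## 4. Two drift estimates

**Proposition 1.** *There are $\eta,\varepsilon_1>0$ such that the following holds almost surely. For every $y\in V_{\rm id}$ with $|y\gamma_n|\to\infty$, the set*
$$\{n:\operatorname{dist}(y\gamma_n,Z)>\varepsilon_1\}$$
*has lower density at least $5\eta$.*

*Proof.* We need a drift function on $Z$ which is large when $u(z)$ is small and changes in a controlled way under lattice translations. For $z,z'\in Z$ with $z'\ne0$, and for $A\ge1$, put
$$h(z,z')=\langle z'-z\rangle^{-3a}|u(z')|^{-a},\qquad S_A(z)=\{z'\ne0:|u(z')|\le A\langle z'-z\rangle^{-2}\},$$
$$\Phi(z)=1+\sum_{z'\in S_1(z)}h(z,z').$$
The sets $S_A(z)$ are finite by (3).

*Step 1: changing the cutoff.* We claim that, uniformly in $z$,
$$\sum_{z'\in S_A(z)\setminus S_1(z)}h(z,z')\le CA^{2r}.\tag{7}$$
Each term is at most $\langle z'-z\rangle^{-a}$. Suppose that two distinct points of $S_A(z)$ lie in the shell $R\le\langle z'-z\rangle<2R$. Their difference $d$ satisfies $|d|\le4R$ and $|u(d)|\le2AR^{-2}$, so (3) gives $R\le CA$. The dyadic shells with $R\le CA$ contain $O(A^{2r})$ lattice points in total. Every other dyadic shell contributes at most $R^{-a}$. This proves (7).

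*Step 2: the drift inequality.* Put $N=6r+1$. If $z'g\in S_1(zg)$, then $z'\in S_A(z)$ with $A=C\|g\|^3$. Also $h(zg,z'g)\le C\|g\|^{4a}h(z,z')$. By (7),
$$\Phi(zg)\le\sum_{z'\in S_1(z)}h(zg,z'g)+C\|g\|^N .$$
By (5), the sum on the right has expectation at most $\Phi(z)/2$.

Similarly, $S_1(z+d)\subset S_{\langle d\rangle^2}(z)$ and $h(z+d,z')\le\langle d\rangle^{3a}h(z,z')$. So (7) gives $\Phi(z+d)\le C\langle d\rangle^N\Phi(z)$.

Choose $p\in(0,1)$ with $\mathbb E\|g\|^{Np}<\infty$, and let $U=\Phi^p\ge1$. By subadditivity and concavity of $x^p$,
$$\mathbb E\,U(zg)\le2^{-p}U(z)+C,\qquad U(z+d)\le C\langle d\rangle^NU(z).\tag{8}$$

*Step 3: summing over all sequences.* Fix $2^{-p}<b_1<b_2<b_3<1$. Choose $L$ so that $\mathbb E\,U(zg)\le b_1U(z)$ whenever $U(z)\ge L$. Define
$$\pi(z,d)=\begin{cases}1&\text{if }d=0\text{ and }U(z)\ge L,\\ \kappa\langle d\rangle^{-N-2r-1}&\text{otherwise.}\end{cases}$$
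For small enough $\kappa\in(0,1)$, (8) gives, for all $z$,
$$\mathbb E\sum_{d\in Z}\pi(z,d)\,U(zg+d)\le b_2U(z).$$
Consequently, for each $z_0\in Z$,
$$\mathbb E\sum_{z_1,\dots,z_n\in Z}U(z_n)\prod_{i=1}^n\pi(z_{i-1},z_i-z_{i-1}g_i)\le b_2^nU(z_0).$$
Apply Markov's inequality and Borel–Cantelli for each of the countably many $z_0$. Almost surely, *every* sequence $(z_i)_{i\ge0}$ in $Z$ satisfies, with $d_i=z_i-z_{i-1}g_i$,
$$\sum_{i=1}^n-\log\pi(z_{i-1},d_i)\ge n\log(1/b_3)\qquad\text{for all large }n.\tag{9}$$

*Step 4: nearest lattice points.* Let $z_i$ be a point of $Z$ nearest to $y\gamma_i$, and let $\delta_i=|z_i-y\gamma_i|$. The $\delta_i$ are uniformly bounded, $z_i\ne0$ for large $i$, and
$$|u(z_i)|\le\delta_i,\qquad|d_i|\le\delta_i+C\|g_i\|\delta_{i-1}.$$
So the $i$-th term of (9) is at most $C_1(1+\log\|g_i\|)$ for a constant $C_1$. By the law of large numbers we can fix $G$ so that, for large $n$, the terms with $\|g_i\|>G$ contribute at most half of the right side of (9).

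Choose $\varepsilon_1$ with $\varepsilon_1(1+CG)<1$ and $\varepsilon_1^{-ap}\ge L$. Suppose that $i$ is large, $\|g_i\|\le G$, and $\delta_{i-1},\delta_i\le\varepsilon_1$. Then $d_i=0$. Moreover $z_{i-1}\in S_1(z_{i-1})$, so $U(z_{i-1})\ge\varepsilon_1^{-ap}\ge L$. The $i$-th term therefore vanishes. Hence
$$\tfrac n2\log(1/b_3)\le2C_1(1+\log G)\,\#\{i\le n:\delta_i>\varepsilon_1\}+O(1),$$
which proves the proposition. ∎

**Proposition 2.** *For every $\eta'>0$ there are $\delta,\kappa>0$ such that, almost surely, for all large $k$ there is a set $\mathcal B_k\subset X$ of measure at most $1/k$ with the following property. If $x\notin\mathcal B_k$ and $w\in\Lambda$ satisfy*
$$|\gamma_k^{-1}w|_\Lambda\le e^{\kappa k},\qquad\operatorname{dist}_k(x,T_wx)\ge e^{-\kappa k},$$
*then $\operatorname{dist}_n(x,T_wx)<\delta$ for at most $\eta'k$ values of $n\in[1,k]$.*

*Proof.* The surface is compact and locally CAT(0). So there is $r_0>0$, smaller than the length of every saddle connection, such that local geodesics shorter than $r_0$ minimize distance. Affine automorphisms preserve local geodesics, because they preserve the condition that an angle at a cone point be at least $\pi$.

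Let $W(p,q)=\operatorname{dist}(p,q)^{-a}$ for $p\ne q$. If $\operatorname{dist}(p,q)<r_0$, the geodesic from $p$ to $q$ consists of at most two segments. The longer one has holonomy $v$ with $|v|\ge\operatorname{dist}(p,q)/2$.

If $\|g\|\operatorname{dist}(p,q)<r_0$, the image of this geodesic is minimizing, so $\operatorname{dist}(\psi_gp,\psi_gq)\ge|gv|$. In all other cases $\operatorname{dist}(\psi_gp,\psi_gq)\ge r_0/\|g\|^2$. By (4),
$$\mathbb E\,W(\psi_gp,\psi_gq)\le\tfrac12W(p,q)+C_0 .$$

Fix $p\ne q$ and apply $\psi_{g_k},\psi_{g_{k-1}},\dots,\psi_{g_1}$ in this order. Let $W_j$ be the value of $W$ after $j$ steps, so that $W_j=\operatorname{dist}_{k-j}(\Psi_kp,\Psi_kq)^{-a}$. For $L\ge1$, the conditional expectation of $W_{j+1}+L$ is always at most $(1+C_0/L)(W_j+L)$. It is at most $\frac34(W_j+L)$ when $W_j\ge4C_0+L$.

Let $\mathcal N$ count the $j<k$ with $W_j\ge4C_0+L$. The two bounds give
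$$\mathbb E\,(4/3)^{\mathcal N}\le(1+C_0/L)^k(W_0+L).$$
For $L$ large in terms of $\eta'$, it follows that
$$\mathbb P(\mathcal N>\eta'k)\le e^{-ck}(W_0+L).$$

Put $\delta=(4C_0+L)^{-1/a}$. Take $q=T_{w'}p$ and integrate this estimate over the $p$ with $\operatorname{dist}(p,q)\ge e^{-\kappa k}$. Then sum over the $O(e^{2r\kappa k})$ vectors $w'\in\Lambda$ with $|w'|_\Lambda\le e^{\kappa k}$. For small $\kappa$, the set of $p$ that are exceptional for some $w'$ has exponentially small expected measure. Let $\mathcal B_k$ be its image under $\Psi_k$, and apply Markov's inequality and Borel–Cantelli. ∎

## 5. Two geometric lemmas

The first lemma turns one large almost period into many arithmetic progressions on which $f$ is nearly constant.

**Lemma 3.** *There are $q_0,c,C>0$ depending only on $X$, and for each integer $M\ge1$ a constant $C_M$, with the following property. Suppose that $\theta$ is not a saddle connection direction, that $f$ is Lipschitz, and that $\|f\circ\varphi_t-f\|\le\varepsilon$ along a sequence $t\to\infty$.*

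*For large $t$ in the sequence, there are a saddle connection vector $v$, cylinders $\mathcal C_1,\mathcal C_2$ with core holonomies $c_1v,c_2v$ where $c\le c_i\le C$, a vector $w\in\Lambda\setminus\{0\}$, and a set $Q$ in the middle half of $\mathcal C_1$ with $m(Q)\ge q_0$, such that:*

1. *$|v|\le Ct$ and $|v\wedge\theta|\le C/t$.*
2. *$w=(n_1c_1-n_2c_2)v$ with integers $1\le n_i\le C_Mt/|v|$, and $M|w|\le c_1|v|/4$.*
3. *Uniformly for $|t'|\le c|v|$ and $0\le j\le M$,*
$$\|f\circ\varphi_{t'}\circ T_{jw}-f\circ\varphi_{t'}\|_{L^2(Q)}\le C_M\varepsilon+o(1).$$

*Proof.* Let $v$ range over saddle connection vectors. By (F1), the areas of the cylinders parallel to $v$ take finitely many values. So do their circumferences divided by $|v|$, and the lengths of the parallel saddle connections divided by $|v|$. In particular the heights of these cylinders lie between $H/|v|$ and $C/|v|$, for some $H>0$.

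An area-one surface with a cone point has a saddle connection of length at most 2. Apply this to $X$ rescaled at time $16t/H$, in the sense of Section 2. We get $v$ with $|v|\le Ct$ and $|v\wedge\theta|\le H/(8t)$. As $\theta$ is not a saddle connection direction, $|v|\to\infty$. After choosing the sign of $v$,
$$t\theta=bv+v',\qquad v'\perp v,\qquad|v'|\le\frac H{8|v|},\qquad c\le b\le\frac t{|v|}.$$

Let $P$ be the derivative of the multitwist in direction $v$. The group $(P-I)\Lambda$ lies in the integer span of the core holonomies. Its rational span is $(P-I)K^2$, which has dimension $r\ge2$ over $\mathbb Q$. So the circumferences are not all commensurable. By connectedness, there are cylinders $\mathcal C_1,\mathcal C_2$ with $c_1/c_2\notin\mathbb Q$ that share a saddle connection. Write its holonomy as $c_0v$.

Measure position along $\mathcal C_i$ by $s\in\mathbb R/c_i\mathbb Z$, in units of $v$, so that the shared saddle connection is $[0,c_0]$ in both cylinders. Let $F_i(s)$ be the value of $f$ on the boundary component of $\mathcal C_i$ containing it. Then $F_1=F_2$ on $[0,c_0]$. Since the heights tend to zero, $f=F_i(s)+o(1)$ uniformly on $\mathcal C_i$.

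The map $\varphi_t$ keeps the middle half of $\mathcal C_i$ inside $\mathcal C_i$ and adds $b$ to $s$. Hence
$$\|F_i(\cdot+b)-F_i\|_{L^2(\mathbb R/c_i\mathbb Z)}\le C\varepsilon+o(1).\tag{10}$$

Apply Dirichlet's simultaneous approximation theorem to a fixed multiple of $b$ that exceeds $c_0$. It gives integers $1\le N\le C_M$ and $n_1,n_2$ such that $Nb\ge c_0$ and
$$\beta_i=Nb-n_ic_i\quad\text{satisfies}\quad|\beta_i|\le c_0/(8M).$$
Then $n_i\ge1$. Since $c_1/c_2$ is irrational, $\beta=\beta_2-\beta_1=n_1c_1-n_2c_2$ is nonzero. The vector $w=\beta v$ satisfies assertion 2, because $c_0\le c_1$.

Shifting $F_i$ by $j\beta_i$ is the same as shifting it by $jNb$. By (10), on $[c_0/4,3c_0/4]$ we have
$$F_1(s+j\beta)\approx F_1(s+j\beta_2)=F_2(s+j\beta_2)\approx F_2(s)=F_1(s),$$
with $L^2$ errors at most $C_M\varepsilon+o(1)$.

Let $Q$ be the part of the middle half of $\mathcal C_1$ where $s\in[3c_0/8,5c_0/8]$. Its area is bounded below independently of $M$. If $|t'|\le c|v|$ with $c$ small, then $\varphi_{t'}$ changes $s$ by at most $c_0/8$ and the height by at most $H/(8|v|)$. Assertion 3 follows. ∎

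The second lemma shows that a short almost period on a single segment produces global almost periods for a whole basis of $\Lambda$.

Fix closed polygonal curves in $X\setminus\Sigma$ whose holonomies $\lambda_1,\dots,\lambda_{2r}$ form a basis of $\Lambda$. Put $X_\ell=\{p:\operatorname{dist}(p,\Sigma)\ge10\ell\}$, and fix $\ell\in(0,1)$ so small that:

- $m(X\setminus X_\ell)\le q_0/10$;
- open discs of radius $10\ell$ centred in $X_\ell$ are embedded Euclidean discs;
- the chosen curves stay at distance at least $11\ell$ from $\Sigma$.

Inside these discs we use additive notation. For $R\ge1$ and $0<\tau_0\le\ell/4$, call a pair of unit vectors $(\theta,\omega)$ *$(R,\tau_0)$-regular* if:

- **(a)** $|\theta\wedge\omega|\ge1/R$;
- **(b)** for each $p\in X_\ell$, every segment of length $R$ parallel to $\omega$ in $X\setminus\Sigma$ meets $I_p=\{p+s\theta:|s|\le\ell\}$;
- **(c)** no saddle connection has holonomy $s\theta+s'\omega$ with $|s|\le\tau_0$ and $|s'|\le2R$.

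Suppose that $\omega$ is neither parallel to $\theta$ nor a saddle connection direction. Then (a) and (b) hold for all large $R$, by minimality. For each $R$, (c) holds for all small $\tau_0$.

**Lemma 4.** *Let $(\theta,\omega)$ be $(R,\tau_0)$-regular, and let $y$ be the linear form with $y(\theta)=1$ and $y(\omega)=0$. Let $F$ be continuous on $X$ and $\zeta$-Lipschitz along segments parallel to $\omega$. Put*
$$D(s)=\|F\circ T_{s\theta}-F\|,\qquad E(p,\tau)^2=\int_{-\ell}^{\ell}|F(p+(s+\tau)\theta)-F(p+s\theta)|^2\,ds .$$
*If $p\in X_\ell$ and $0<|\tau|\le\tau_0$, then*
$$D(y(\lambda_i))\le C_R\,\frac{E(p,\tau)+\zeta}{|\tau|}\qquad(1\le i\le2r),$$
*where $C_R$ depends only on $R$ and the fixed data on $X$.*

*Proof.* We first show that
$$D(\tau)\le C_R\,(E(p,\tau)+\zeta)\qquad\text{for all }p\in X_\ell,\ |\tau|\le\tau_0.\tag{11}$$
For almost every $x$, the segment from $x$ to $T_{\tau\theta}x$ avoids $\Sigma$. Slide it a distance $R$ in each of the directions $\pm\omega$. If both slides met $\Sigma$, the first cone points met on the two sides would be joined, inside the swept parallelogram, by a saddle connection forbidden by (c). So one slide avoids $\Sigma$.

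By (b), there are then $q\in I_p$ and $|h|\le R$ with $x=T_{h\omega}q$ and $T_{\tau\theta}x=T_{h\omega}(q+\tau\theta)$. Thus
$$|F(T_{\tau\theta}x)-F(x)|\le|F(q+\tau\theta)-F(q)|+2R\zeta .$$
The map $(q,h)\mapsto T_{h\omega}q$ has Jacobian at most one, so integration gives (11).

Now let $\tau\neq0$. Develop the $i$-th curve, starting at a point $p_0$, as a plane path from $0$ to $\lambda_i$. Divide it into $N\le C_R/|\tau|$ arcs of length at most $|\tau|/R$. In the basis $(\theta,\omega)$, round the first coordinate of each division point down to a multiple of $|\tau|$.

By (a), consecutive rounded points are joined by a step $0$ or $\pm\tau\theta$, followed by a step $h\omega$ with $|h|\le|\tau|$. The resulting staircase stays within $4|\tau|\le\ell$ of the path. It ends at $\lambda_i+\tau^*\theta$, for some $|\tau^*|\le|\tau|$.

Start this staircase at any $x$ within $2\ell$ of $p_0$. It follows the closed curve through Euclidean discs, so it ends at $x+\tau^*\theta$. Each step preserves $m$. Therefore
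$$\|F\circ T_{\tau^*\theta}-F\|_{L^2(B(p_0,2\ell))}\le N(D(\tau)+\zeta).$$
By Fubini, some $p^*\in B(p_0,\ell)\subset X_\ell$ has $E(p^*,\tau^*)\le CN(D(\tau)+\zeta)$. By (11), $D(\tau^*)\le C_RN(D(\tau)+\zeta)$.

Finally, $y(\lambda_i)+\tau^*=j\tau$ for an integer $|j|\le N$. Since $D$ is even and subadditive, $D(y(\lambda_i))\le ND(\tau)+D(\tau^*)$. Bounding $D(\tau)$ by (11) completes the proof. ∎

## 6. Proof of Theorem C

### Choice of constants

Take $\eta,\varepsilon_1$ from Proposition 1. Make the following choices in order.

1. Choose $R$ and then $\tau_0$ so that $(\theta,\omega)$ is $(R,\tau_0)$-regular with probability greater than $1-\eta$.
2. Choose $M$ so that any collection of at least $(M+1)/2$ points of $X$ contains two at distance at most $\tau_0/R$.
3. Take $\delta,\kappa$ from Proposition 2, with $\eta'=\eta/(10(M+1)^2)$.
4. Using (6), choose $n_0$ and then $A$ so that $\mathbb P(\rho'_{n_0}\le\delta/2,\ \rho_{n_0}\le A)>1-\eta$.

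All these constants depend only on $X$ and $\mu$. Fix a realization of the walk satisfying (6), Propositions 1 and 2, and Birkhoff's theorem for the events in choices 1 and 4. We also require that $\theta$ is not a saddle connection direction.

Let $f$ be Lipschitz with mean zero and $\|f\|=1$. Suppose that $\|f\circ\varphi_t-f\|\le\varepsilon$ along a sequence $t\to\infty$. We shall bound $\varepsilon$ below in terms of the chosen constants. All limits below are along this sequence.

Take $v,w,Q$ from Lemma 3. Put $k=\lfloor(\log t)/\chi\rfloor$, and for $x\in Q$ put $x_j=T_{jw}x$, $0\le j\le M$.

### Step 1: the points $x_j$ are separated at most levels

Decomposing $v$ in the basis $(\theta,\omega)$ gives
$$c\le|\gamma_n^{-1}v|\le C(\theta,\omega)\Big(\frac{|v|}{\rho_n}+\frac1{t\rho_n'}\Big).$$
The lower bound holds because $\gamma_n^{-1}v$ is a saddle connection vector.

Taking $n=k$ gives $|\gamma_k^{-1}v|=e^{o(k)}$. For $n=\lfloor sk\rfloor$ with fixed $s\in(0,1)$, the second term tends to zero, so $|v|\ge e^{s\chi k+o(k)}$. As $s$ is arbitrary, $t/|v|=e^{o(k)}$.

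By assertion 2 of Lemma 3, $\gamma_k^{-1}w$ is thus a combination, with integer coefficients of size $e^{o(k)}$, of the holonomies of two closed curves of length $e^{o(k)}$. Together with (3), this gives
$$|\gamma_k^{-1}w|_\Lambda\le e^{o(k)},\qquad|\gamma_k^{-1}w|\ge e^{-o(k)}.$$

The cylinder $\Psi_k^{-1}\mathcal C_1$ has area bounded below and circumference $e^{o(k)}$, so its height is at least $e^{-o(k)}$. The points $\Psi_k^{-1}x_j$ lie on one closed geodesic in its middle half, and they span at most a quarter of that geodesic. Hence
$$\operatorname{dist}_k(x_i,x_j)\ge e^{-o(k)}\qquad(i\ne j).$$

So Proposition 2 applies to all the pairs $(x_i,x_j)=(x_i,T_{(j-i)w}x_i)$, except when $x$ lies in a set of measure at most $(M+1)/k$. Let
$$Q_n=\{x\in Q:\operatorname{dist}_n(x_i,x_j)<\delta\text{ for some }i\ne j\}.$$
Then
$$\sum_{n=1}^km(Q_n)\le\frac{\eta k}{10}\,m(Q)+M+1 .$$
For large $k$, at most $\eta k/2$ values of $n\le k$ have $m(Q_n)>m(Q)/4$.

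Call $n\in[\sqrt k,k/2]$ *good* if:

- $(\theta_n,\omega_n)$ is $(R,\tau_0)$-regular;
- $\rho_n'/\rho'_{n-n_0}\le\delta/2$ and $\rho_n/\rho_{n-n_0}\le A$;
- $m(Q_{n-n_0})\le m(Q)/4$.

By Birkhoff's theorem and the preceding count, for large $k$ the good values make up a proportion at least $1-4\eta$ of $[1,k/2]$.

### Step 2: each good level gives a basis of almost periods

Let $n$ be good. In this step $C$ depends only on the chosen constants, and $o(1)$ is uniform in $n$.

Put $F=f\circ\Psi_n$ and $p_j=\Psi_n^{-1}x_j$. Along $\omega_n$, the function $F$ is $\zeta$-Lipschitz with $\zeta=\operatorname{Lip}(f)\rho_n'=o(1)$. For $x\in Q$ let
$$J(x)=\sum_{j=0}^M\int_{-\ell}^\ell|f(\varphi_{s\rho_n}x_j)-f(\varphi_{s\rho_n}x)|^2\,ds .$$
Since $n\le k/2$ and $|v|=e^{\chi k+o(k)}$, we have $\rho_n=o(|v|)$. By assertion 3 of Lemma 3, the mean of $J$ over $Q$ is at most $C\varepsilon^2+o(1)$.

Each map $x\mapsto p_j$ preserves measure. So the mean over $Q$ of the proportion of indices $j$ with $p_j\notin X_\ell$ is at most $1/10$. By Markov's inequality, and because $\frac14+\frac15+\frac14<1$, there is $x\in Q$ such that:

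- $J(x)\le C\varepsilon^2+o(1)$;
- at least half of the $p_j$ lie in $X_\ell$;
- $x\notin Q_{n-n_0}$.

By the choice of $M$, there are $i\ne j$ with $p_i,p_j\in X_\ell$ at distance at most $\tau_0/R$. By (a),
$$p_j=p_i+\tau\theta_n+\tau'\omega_n,\qquad|\tau|,|\tau'|\le\tau_0 .$$
Separation at level $n-n_0$ gives
$$\delta\le\operatorname{dist}_{n-n_0}(x_i,x_j)\le|\tau|\frac{\rho_n}{\rho_{n-n_0}}+|\tau'|\frac{\rho_n'}{\rho'_{n-n_0}}\le A|\tau|+\frac\delta2 .$$
Hence $|\tau|\ge\delta/(2A)$.

For $|s|\le\ell$ we have $F(p_j+s\theta_n)=f(\varphi_{s\rho_n}x_j)$, and this differs from $F(p_i+(s+\tau)\theta_n)$ by at most $\zeta$. So, for the pair $(\theta_n,\omega_n)$,
$$E(p_i,\tau)\le2\sqrt{J(x)}+C\zeta\le C\varepsilon+o(1).$$

Let $y\in V_{\rm id}$ be given by $y(\theta)=1$ and $y(\omega)=0$. The corresponding form for $(\theta_n,\omega_n)$ is $\rho_n^{-1}y\gamma_n$. Apply Lemma 4 and conjugate by $\Psi_n$. We obtain
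$$\|f\circ\varphi_{y(\gamma_n\lambda)}-f\|\le C\varepsilon+o(1)\qquad\text{for }\lambda\in\{\lambda_1,\dots,\lambda_{2r}\}.\tag{12}$$

### Step 3: the spectral measure

Let $\sigma_f$ be the spectral probability measure of $f$, so that
$$\|f\circ\varphi_s-f\|^2=\int|e^{2\pi i\xi s}-1|^2\,d\sigma_f(\xi).$$
The flow is ergodic and $f$ has mean zero, so $\sigma_f(\{0\})=0$. As the $\lambda_j$ form a basis of $\Lambda$,
$$\operatorname{dist}(\xi y\gamma_n,Z)^2\le C\sum_{j=1}^{2r}|e^{2\pi i\xi y(\gamma_n\lambda_j)}-1|^2 .$$

Put $P_n=\sigma_f\{\xi:\operatorname{dist}(\xi y\gamma_n,Z)>\varepsilon_1\}$. By (12) and Markov's inequality, $P_n\le C_*\varepsilon^2+o(1)$ for every good $n$, where $C_*$ depends only on $X$ and $\mu$. Therefore
$$\frac2k\sum_{n\le k/2}P_n\le4\eta+C_*\varepsilon^2+o(1).$$

On the other hand, $y\gamma_n(\theta_n)=\rho_n\to\infty$. So Proposition 1 applies to $\xi y$ for every $\xi\ne0$. By Fatou's lemma, the same averages have lower limit at least $5\eta$. We conclude that
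$$\varepsilon\ge\varepsilon_0:=\sqrt{\eta/C_*}.$$

This proves the gap for mean-zero Lipschitz functions, and by density for all mean-zero functions in $L^2$. It holds for almost every realization of the walk, hence for $\nu$-almost every direction. Taking $\mu$ as in (F3) proves Theorem C. ∎
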